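\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Uniqueness Characterizes Rapid Mixing for the Hardcore Model\\ on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on the square lattice, uniqueness of the Gibbs measure is exactly the condition for polynomial mixing of the Glauber dynamics. This holds for the hardcore model at every fugacity, and more generally for every antiferromagnetic two-spin system. No rate of correlation decay is assumed. Specifically:
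\begin{enumerate}
\item If the Gibbs measure on $\Z^2$ is unique, then the mixing time on the $L\times L$ torus, $L$ even, is $O(L^C)$ for an absolute constant $C$. Otherwise it is $e^{\Omega(L)}$.
\item The uniqueness region is closed. Hence the order parameter vanishes continuously at the phase transition, and the dynamics mixes in polynomial time at the critical point.
\end{enumerate}
For the hardcore model, rapid mixing was known for $\lambda<2.538$ and slow mixing for $\lambda>5.3506$, while the transition is predicted near $3.796$. We prove approximate tensorization of variance by recursing on random separators found inside the configuration. We obtain these separators from a self-duality that holds for all values of the parameters once a fair coin is placed in each face of the lattice.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{two-spin system} on a finite graph $G=(V,E)$ has parameters $\beta>0$, $\gamma\ge0$ and $\lambda>0$. Its \emph{Gibbs distribution} is
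\begin{equation}\label{eq:gibbs}
\mu(x)\ \propto\ \beta^{m_0(x)}\gamma^{m_1(x)}\lambda^{|x|},\qquad x\in\{0,1\}^V,
\end{equation}
where $m_i(x)$ counts the edges with both endpoints equal to $i$, and $|x|$ counts the ones. The system is \emph{antiferromagnetic} if $\beta\gamma\le1$. The main example is the hardcore model of independent sets, with $\beta=1$ and $\gamma=0$. Another is the antiferromagnetic Ising model in an external field, with $\beta=\gamma<1$.

Each step of the \emph{Glauber dynamics} resamples the spin of a uniformly random vertex given all other spins. Its convergence is governed by the best multiplier $K$ in the inequality
\begin{equation}\label{eq:AT}
\Var f\le K\sum_{v\in V}\E[\Var_v f]\qquad\text{for all } f,
\end{equation}
called \emph{approximate tensorization (AT) of variance}.

A guiding question is whether the dynamics slows down exactly when the infinite system has more than one Gibbs measure. For the hardcore model on worst-case graphs of maximum degree $\Delta$ the answer is yes, with the $\Delta$-regular tree as the infinite system \cite{Wei06,MWW09,Sly10,ALO20}. Mixing remains polynomial at the threshold itself \cite{CCYZ25}.

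Less is known in the plane. Chen \cite{Che23} proved \eqref{eq:AT} by recursively factorizing along balanced separators. He showed that strong spatial mixing (SSM) implies nearly linear mixing time for the hardcore model on bounded-degree planar graphs. Without SSM his bound is $e^{O(\sqrt n)}$ on $n$ vertices. SSM requires exponential decay of correlations under all pinnings, and it is not expected to hold at a critical point. This leaves open how much correlation decay polynomial mixing really needs.

The classical test case is the hardcore model on $\Z^2$. Numerical work places its transition at $\lambda\approx3.796$ \cite{GF65,BET80}. Refinements of Weitz's tree recursion give SSM, and so rapid mixing, for $\lambda<2.538$ \cite{RSTVY13,VVY15,SSSY17}. That approach cannot pass $3.4$ \cite{VVY15}. Contour arguments give phase coexistence and slow mixing for $\lambda>5.3506$ \cite{Ran06,BCGRT19}. The general theorems that turn spatial mixing into rapid mixing on $\Z^2$ assume exponential decay \cite{MO94,MOS94}. Polynomial mixing at criticality was proved for the zero-field Ising model and the three-state Potts model \cite{LS12,GL18}. Those proofs use self-dual random-cluster representations, and the hardcore model has neither such a representation nor an exact solution available.

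We prove that uniqueness alone is sufficient, and that it is necessary. Call $(a,b)\in\Z^2$ even or odd according to the parity of $a+b$. The \emph{even boundary condition} puts spin $1$ on even vertices and $0$ on odd vertices. The \emph{odd boundary condition} does the opposite.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every antiferromagnetic two-spin system.
\begin{enumerate}
\item Suppose the Gibbs measure on $\Z^2$ is unique. Then the Glauber dynamics on the torus $(\Z/L\Z)^2$, $L$ even, has mixing time $O(L^C)$. On any finite $D\subseteq\Z^2$ with the even or the odd boundary condition, it has mixing time $O(|D|^C)$.
\item Suppose the Gibbs measure on $\Z^2$ is not unique. Then the mixing time on the torus $(\Z/L\Z)^2$, $L$ even, is $e^{\Omega(L)}$.
\end{enumerate}
The implicit constants depend only on $(\beta,\gamma,\lambda)$.
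\end{theorem}

Our second result says that transition points belong to the first case. Let $m(\beta,\gamma,\lambda)$ be the probability of spin $1$ at the origin in the infinite-volume limit with even boundary, minus the same probability with odd boundary. This order parameter vanishes exactly when the Gibbs measure is unique.

\begin{theorem}\label{thm:continuity}
Among antiferromagnetic parameters $(\beta,\gamma,\lambda)$, those with a unique Gibbs measure on $\Z^2$ form a relatively closed set. The function $m$ is continuous at every point of this set.

In particular, let $\lambda_c$ be the infimum of the fugacities at which the hardcore model on $\Z^2$ has several Gibbs measures. Then the Gibbs measure is unique at $\lambda_c$, we have $m\to0$ as $\lambda\to\lambda_c$, and part 1 of \cref{thm:main} holds for all $\lambda\le\lambda_c$.
\end{theorem}

To our knowledge both theorems are new for the hardcore model and for the Ising antiferromagnet in a nonzero field. We do not compute $\lambda_c$. We also do not prove that uniqueness fails for all $\lambda>\lambda_c$; on some graphs it does not \cite{BHW99}. \Cref{thm:main} holds at each $\lambda$ whatever the shape of the phase diagram. Our exponent $C$ is very large, and we do not treat other boundary conditions.

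The proof has two parts. The first is a factorization argument in the spirit of \cite{LS12,Che23}. After the spins on one sublattice are reversed, the system is monotone, and a circuit of minus spins acts as a separator. Suppose such circuits appear with constant probability at every scale, even under a plus boundary condition at a comparable distance. We show that the variance in a box then factorizes, with constant loss, into boxes of half the size. The recursion of \cite{LS12} needs crossings that reach the boundary of the block, which we cannot supply. Instead we freeze the interior of each circuit once we have found it, so that later updates see only minus spins there.

The second part derives the circuits from uniqueness. Reversing one sublattice makes a unit translation exchange plus and minus. Adding an independent fair spin in each face turns the lattice into a triangulation, where plus and minus crossings are dual. The resulting site percolation is self-dual for \emph{all} parameters. We can therefore follow the renormalization scheme of Duminil-Copin, Sidoravicius and Tassion \cite{DST17}, as developed in \cite{DGPS21,DT20}. It uses symmetric domains in the manner of Beffara and Duminil-Copin \cite{BD12}. Their theorems do not cover our models, so we prove every estimate we need. The constants are absolute, and this is what gives \cref{thm:continuity}.

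\paragraph{Paper organization.}
\Cref{sec:pre} sets up the monotone representation. \Cref{sec:approach} derives AT from circuit probabilities. \Cref{sec:dichotomy} proves a dichotomy for these probabilities, and \cref{sec:main} deduces the main theorems. The proofs of two crossing lemmas are deferred to \cref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Block variances}

For $B\subseteq V$, let $\Var_Bf$ be the variance of $f$ given the spins outside $B$. If a $\sigma$-algebra $\mathcal G$ determines those spins, then
\begin{equation}\label{eq:finer}
\E[\Var(f\mid\mathcal G)]\le\E[\Var_Bf].
\end{equation}
The optimal multiplier $K$ in \eqref{eq:AT} for a product of independent systems is the largest of the multipliers of the factors. The relaxation time of the Glauber dynamics is $K|V|$. For fixed parameters and bounded degree, the mixing time is therefore $O(K|V|^2)$ and $\Omega(K|V|-1)$; see \cite[Chapter 12]{LP17}.

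\subsection{A monotone and self-dual representation}

Fix an antiferromagnetic system. For $v\in\Z^2$ put $\sigma_v=+$ if $v$ is even and $x_v=1$, or if $v$ is odd and $x_v=0$. Otherwise put $\sigma_v=-$. The even and odd boundary conditions become all plus and all minus.

Let $\T$ be the triangulation obtained from $\Z^2$ by adding the center of each face and joining it to the four corners. We call its vertices \emph{sites}. Face centers carry independent uniform spins in $\{-,+\}$, which interact with nothing. Paths and clusters always refer to $\T$, and distances to the $\ell_\infty$ norm. The words ``even'' and ``odd'' apply only to sites of $\Z^2$.

For finite $D\subseteq\T$ and any $\tau\in\{-,+\}^\T$, let $\mu_D^\tau$ be the distribution on configurations that equal $\tau$ outside $D$. Its weights are those of \eqref{eq:gibbs} for the vertices in $D$ and the edges of $\Z^2$ meeting $D$. It is always defined, since $x\equiv0$ on $D$ has positive weight. We use four properties.

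\begin{enumerate}[(P1)]
\item \emph{Markov property.} Given the spins outside $D'\subseteq D$, the law is $\mu_{D'}^\sigma$. On $D'$ it depends only on the $\Z^2$-neighbors of $D'$.

\item \emph{Monotonicity.} Each $\mu_D^\tau$ is positively associated, and it is stochastically increasing in $\tau$. Freezing some sites of $D$ to plus increases the measure, and freezing them to minus decreases it.

\item \emph{Symmetry.} An isometry of $\Z^2$ either preserves parity or reverses it. In the first case it maps the model to itself. In the second case it does so after all spins are flipped.

\item \emph{Duality.} A rectangle with corners in $\Z^2$ has either a minus path between its left and right sides or a plus path between its top and bottom, but not both. The same holds with the signs exchanged.
\end{enumerate}

For (P2), note that the edge weights are $1$ on equal signs and $\beta$ or $\gamma$ on unequal signs. They are log-supermodular because $\beta\gamma\le1$, so the FKG and Holley inequalities apply. The claim about freezing then follows from (P1). Examples of parity-reversing isometries are the unit translations, the reflections in half-integer horizontal or vertical lines, and the quarter turns about face centers. Property (P4) holds because $\T$ is a triangulation.

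Let $\Lambda_n(y)$ be the set of sites within distance $n$ of $y\in\Z^2$, and let $\partial\Lambda_n(y)$ be those at distance exactly $n$. We omit $y$ when it is the origin. The measures $\mu^+_{\Lambda_n}$ decrease to a limit $\mu^+$, and the measures $\mu^-_{\Lambda_n}$ increase to a limit $\mu^-\le\mu^+$. Both limits are positively associated and invariant under parity-preserving isometries. The Gibbs measure is unique exactly when $\mu^+=\mu^-$. We add face spins on even tori in the same way.

\subsection{Explorations and circuits}

The \emph{minus exploration from} $X\subseteq D$ first reveals $X$. It then keeps revealing the neighbors in $D$ of revealed minus sites. When it stops, every revealed minus site is joined to $X$ by a minus path, and every revealed neighbor of the unrevealed set $D'$ is plus. The conditional law on $D'$ is therefore the one obtained by freezing $D\setminus D'$ to plus. The \emph{plus exploration} is defined symmetrically. We also use the standard fact that an extremal crossing, such as the leftmost one, is determined by the spins on it and on one side of it.

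Our basic event and its probability are
\[
A_n(y)=\{\text{no plus path joins }\Lambda_n(y)\text{ to }\partial\Lambda_{2n}(y)\},
\qquad u_n=\mu^+_{\Lambda_{10n}}(A_n).
\]
The event $A_n(y)$ is decreasing, and it holds whenever a minus circuit winds around the annulus. By (P1) and (P2), for even $y$,
\begin{equation}\label{eq:un}
\mu_D^\tau(A_n(y))\ge u_n\qquad\text{if }\tau=-\text{ on }\Lambda_{10n}(y)\setminus D.
\end{equation}

\section{Approximate Tensorization via Random Separators}\label{sec:approach}

\begin{proposition}\label{prop:AT}
Suppose $u_n\ge c>0$ for all $n\ge n_0$. There is an exponent $C$, depending only on $c$, such that AT of variance holds with multiplier $O(L^C)$ on the torus of even side $L$, and with multiplier $O(|D|^C)$ for every $\mu_D^-$.
\end{proposition}

The proposition follows by iterating one block factorization. In this section $\mu$ is either $\mu_V^-$ for a finite $V\subseteq\T$, or the torus measure with site set $V$. Blocks are always intersected with $V$.

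\begin{lemma}\label{lem:block}
Assume the hypothesis of \cref{prop:AT}. Let $r\ge n_0$ and $R=20r$, and on the torus assume $L\ge50r$. Let $B\subseteq V$, and let $y_1,\dots,y_N$ be even sites such that the boxes $\Lambda_r(y_j)$ cover all sites within distance $2R+1$ of $B$. Then for every $f$,
\[
\E[\Var_Bf]\le 4Nc^{-2N}\sum_{j=1}^N\E[\Var_{\Lambda_R(y_j)}f].
\]
\end{lemma}

\begin{proof}
Call $y_j$ \emph{outer} if $\Lambda_{R+1}(y_j)\cap B=\emptyset$, and \emph{inner} otherwise. Number the outer centers first.

\emph{Frozen sets.} We associate sets $H_0\subseteq H_1\subseteq\cdots$ with a configuration $\sigma$. Let $H_0$ be the complement of $V$, which is empty on the torus. Given $H_{j-1}$, consider $\sigma$ with $H_{j-1}$ overwritten by minus spins. If this configuration is not in $A_r(y_j)$, then $H_j$ and all later sets are undefined. Otherwise run its plus exploration from $\Lambda_r(y_j)$, which stays in $\Lambda_{2r}(y_j)$. Add the revealed sites to $H_{j-1}$ to obtain $H_j$. By induction, whenever $H_j$ is defined:
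\begin{enumerate}[(a)]
\item every configuration that agrees with $\sigma$ on $H_j$ has the same sets $H_0,\dots,H_j$;
\item every site of $H_j$ with a neighbor outside $H_j$ is minus in $\sigma$.
\end{enumerate}

\emph{Updates.} The update $U_j$ resamples $D_j=\Lambda_R(y_j)\setminus H_{j-1}$ from its conditional law. If $H_{j-1}$ is undefined, it does nothing. By (a), $U_j$ resamples $\mu$ within a class of a fixed partition of the configurations. Each class determines the spins outside $\Lambda_R(y_j)$. So $U_j$ preserves $\mu$, and \eqref{eq:finer} gives, for $\sigma\sim\mu$,
\begin{equation}\label{eq:increment}
\E\big[(f(\sigma)-f(U_j\sigma))^2\big]\le2\,\E[\Var_{\Lambda_R(y_j)}f].
\end{equation}

\emph{Coupling.} Take two configurations that agree outside $B$, and apply $U_1,\dots,U_N$ to both. Say that step $j$ \emph{succeeds} if afterwards the copies have the same defined set $H_j$ and agree on it. We show that, given success at all earlier steps, step $j$ can be coupled to succeed with probability at least $c^2$. Write $y=y_j$ and $H=H_{j-1}$. By (b), overwriting $H$ with minus spins does not change the law of the update, so we do this in both copies.

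If $y$ is outer, the copies still agree outside $B$, and we update them identically. By \eqref{eq:un}, $A_r(y)$ then holds with probability at least $c$.

If $y$ is inner, introduce a third configuration $\omega$ on $D_j$. Its boundary condition is minus on $H$ and plus elsewhere, so its law dominates both updates. Run the plus exploration of $\omega$ from the sites of $D_j$ at distance at least $4r$ from $y$. Sample each revealed site in all three configurations from its conditional marginal, using one common uniform variable. By (P2), $\omega$ stays above both copies.

By \eqref{eq:un} with $n=2r$, with probability at least $c$ no revealed plus site of $\omega$ lies in $\Lambda_{2r}(y)$. The revealed sites in that box are then minus in both copies. The unrevealed set $D'$ has minus boundary in both copies, so we fill it with one common sample of $\mu_{D'}^-$. The copies now agree on $\Lambda_{2r}(y)$. By \eqref{eq:un} again, $A_r(y)$ holds with conditional probability at least $c$, and then the step succeeds.

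After a failure we continue the two copies independently. Suppose all steps succeed. The copies could only have differed in $B$ or in the blocks of inner centers. These sites lie within distance $2R+1$ of $B$, hence in $H_N$. So the final configurations are equal.

\emph{Conclusion.} Start from $\sigma,\sigma'\sim\mu$ that agree outside $B$ and are conditionally independent in $B$. For each starting pair, the copies coalesce with probability at least $c^{2N}$. On that event, $f(\sigma)-f(\sigma')$ is a sum of $2N$ increments. Each copy on its own is stationary throughout. Cauchy--Schwarz and \eqref{eq:increment} give
\[
2c^{2N}\E[\Var_Bf]=c^{2N}\E\big[(f(\sigma)-f(\sigma'))^2\big]
\le 8N\sum_{j=1}^N\E[\Var_{\Lambda_R(y_j)}f].\qedhere
\]
\end{proof}

\begin{proof}[Proof of \cref{prop:AT}]
Let $r_i=2^in_0$, and let $w_i$ be the maximum of $\E[\Var_{\Lambda_{20r_i}(y)}f]$ over even $y$. Apply \cref{lem:block} with $r=r_i$ and $B=\Lambda_{40r_i}(y)$. The number of centers needed is bounded by an absolute constant. Hence $w_{i+1}\le K_0w_i$ with $K_0=K_0(c)$, provided on the torus that $50r_i\le L$.

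Up to translation there are finitely many conditional systems inside a box of radius $20n_0$. Each has an irreducible Glauber dynamics, since ones can be turned into zeros one at a time. Therefore $w_0=O\big(\sum_v\E[\Var_vf]\big)$.

On the torus we may assume $L\ge50n_0$. Choose $i$ with $50r_i\le L<100r_i$. \Cref{lem:block} with $B=V$ gives $\Var f=O(w_i)=O(K_0^iw_0)$, and $i\le\log_2L$. For $\mu_D^-$ we may assume that $D$ is connected, since its components are independent. Then $D$ lies in a box $\Lambda_{20r_i}(y)$ with $y$ even and $i=\lceil\log_2|D|\rceil$. So $\Var f\le w_i\le K_0^iw_0$.
\end{proof}

\section{A Dichotomy for Circuit Probabilities}\label{sec:dichotomy}

We now show that the hypothesis of \cref{prop:AT} is equivalent to uniqueness. From here on $n_0=2000$, and the constants $c_i,C_i$ are positive and absolute.

\begin{theorem}\label{thm:dichotomy}
There is an absolute constant $c_*>0$ with the following properties.
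\begin{enumerate}
\item If $u_n\ge c_*$ for all $n\ge n_0$, then $\mu^+=\mu^-$.
\item If $u_n<c_*$ for some $n\ge n_0$, then $\mu^+\ne\mu^-$, and as $M\to\infty$,
\begin{equation}\label{eq:arm}
\mu^+(\text{a minus path joins }\Lambda_1\text{ to }\partial\Lambda_M)\le e^{-\Omega(M)}.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Tools for crossing probabilities}

The first tool is an estimate of Russo--Seymour--Welsh type. Consider a band $\R\times[0,h]$ with integer $h\ge400$. Let $d=2\lfloor h/200\rfloor$, an even integer between $h/200$ and $h/100$. The segments $[jd,(j+1)d]\times\{0\}$, $j\in\Z$, are called \emph{windows}. A measure $\nu$ is \emph{admissible} for the band if:
\begin{itemize}
\item it is positively associated;
\item it is invariant under reflections in integer vertical lines, and hence under even horizontal translations;
\item for every set $D$ in the band of diameter at most $h$, its conditional law given the spins outside $D$ is $\mu_D^\sigma$.
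\end{itemize}

\begin{lemma}\label{lem:rsw}
Let $\nu$ be admissible. Let $p$ be the probability that a minus path in the band joins a given window to the top of the band. Then any rectangle $[a,a+\ell]\times[0,h]$ with $\ell\ge h$ is crossed horizontally by a minus path with probability at least $(p/5)^{1000\ell/h}$.
\end{lemma}

By (P3), the lemma also holds for plus paths and for every image of the band under an isometry of $\Z^2$. The second tool moves a plus boundary inward.

\begin{lemma}\label{lem:push}
Let $L\ge n\ge n_0$. Consider a rectangle with corners in $\Z^2$, of width $2L$ and height at most $L$. Let its boundary condition be plus on the top, left and right, and arbitrary on the bottom. With probability at least $c_1^{L/n}$, no minus path in the rectangle joins the bottom side to height $n$ above it. The same holds upside down.
\end{lemma}

Both lemmas are proved in \cref{sec:proofs}. We record a consequence of the first.

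\begin{lemma}\label{lem:circuit}
Let $n\ge n_0$, and let $\nu$ be $\mu^+$, $\mu^-$, or the measure on an even torus of side at least $10n$. Suppose that some $4n\times n$ rectangle is crossed in the short direction by a minus path with probability $q$. Then $\nu(A_n)\ge(q/C_1)^{C_1}$. Moreover, $\nu(A_n)\ge c_2$ for $\mu^-$ and for the torus.
\end{lemma}

\begin{proof}
View the torus measure as a periodic measure on the plane. Each $\nu$ is invariant under parity-preserving isometries. These act transitively on horizontal and vertical bands of width $n$, and $\nu$ is admissible for each band. A union bound over windows gives $p\ge q/802$. Lengthwise minus crossings of $[-2n,2n]\times[n,2n]$ and of its three rotations about the origin together imply $A_n$. The first claim follows from \cref{lem:rsw} and positive association.

For the second claim, take a square whose side is the odd number among $n$ and $n+1$. The quarter turn about its center reverses parity. So the $\mu^-$-probability of a horizontal plus crossing equals the $\mu^+$-probability of a vertical minus crossing. The latter is at most the $\mu^-$-probability of a vertical minus crossing. By (P4), we get $q\ge1/2$ for $\mu^-$. On the torus, (P3) and (P4) give $q\ge1/2$ directly.
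\end{proof}

\subsection{Renormalization}

Let $n\ge n_0$ and $M\ge40n$. Put $x_j=(20nj,0)$ for the integers $j$ with $|j|\le M/(40n)$. Let $N\ge M/(40n)$ be the number of these points, and let $\cA=\bigcap_jA_n(x_j)$. This event depends only on sites of $\Lambda_M$ with heights in $[-2n,2n]$.

\begin{lemma}\label{lem:renorm}
We have $\mu^+_{\Lambda_{10M}}(\cA)\le(C_2u_n)^N$.
\end{lemma}

\begin{proof}
Let $L=10M$, so that $L/n\le400N$. We first replace $\Lambda_L$ by the thin rectangle
\[
T=[-L,L]\times[-3n-1,3n+2].
\]
Let $P$ be the event that no minus path in $\Lambda_L$ joins height $2n+1$ to height $3n+1$, and none joins height $-2n-1$ to height $-3n-1$. Apply \cref{lem:push} to $[-L,L]\times[2n+1,L]$ and to its mirror image, each time conditioning on all other spins. This gives
\[
\mu^+_{\Lambda_L}(\cA\cap P)\ge c_1^{2L/n}\mu^+_{\Lambda_L}(\cA).
\]
Now run the minus exploration from all sites whose height has absolute value at least $3n+1$. On $P$ it reveals no minus site at heights in $[-2n,2n]$. The unrevealed set lies in $T$ and has plus boundary. Since $\cA$ is decreasing, (P2) gives $\mu^+_{\Lambda_L}(\cA\cap P)\le\mu_T^+(\cA)$. Hence
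\begin{equation}\label{eq:thin}
\mu^+_{\Lambda_L}(\cA)\le c_1^{-800N}\mu_T^+(\cA).
\end{equation}

Next we separate the events $A_n(x_j)$ from one another. Let \emph{cell} $j$ be the part of $T$ within horizontal distance $9n$ of $x_j$. The cells are disjoint. On each side of $\Lambda_{2n}(x_j)$, and disjoint from it, the cell contains a square of odd side $6n+3$ spanning the height of $T$.

Suppose such a square has plus boundary above and below, and minus boundary on its left and right. By the quarter-turn symmetry and (P4), a vertical plus crossing has probability $1/2$. So under $\mu_T^+$ it has probability at least $1/2$, whatever the spins outside the square. Let $F_j$ be the event that $A_n(x_j)$ holds and both squares of cell $j$ have vertical plus crossings. Then
\[
\mu_T^+\Big(\bigcap_jF_j\Big)\ge4^{-N}\mu_T^+(\cA).
\]

Condition on the spins outside cell $j$, and run the minus exploration of the cell from its left and right sides. On $F_j$ it reveals no minus site of $\Lambda_{2n}(x_j)$. The unrevealed set lies in $\Lambda_{10n}(x_j)$ and has plus boundary. So the conditional probability of $F_j$ is at most $u_n$. Each $F_j$ depends only on its own cell, and therefore $\mu_T^+(\cA)\le(4u_n)^N$. Together with \eqref{eq:thin}, this proves the lemma.
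\end{proof}

\begin{proof}[Proof of \cref{thm:dichotomy}]
We bound $\mu^+_{\Lambda_{10M}}(\cA)$ from below in two ways.

First, run the plus exploration from the sites at distance at least $2M$ from the origin. With probability $u_M$ it reveals no plus site of $\Lambda_M$. In that case the conditional law on $\Lambda_M$ is dominated by $\mu^-$. By \cref{lem:circuit} and positive association, $\mu^-(\cA)\ge c_2^N$. \Cref{lem:renorm} now gives
\begin{equation}\label{eq:renorm}
u_M\le(C_2u_n/c_2)^N.
\end{equation}

Second, $\Lambda_M(x_j)\subseteq\Lambda_{10M}$ for every $j$. So (P2) gives $\mu^+_{\Lambda_{10M}}(\cA)\ge\mu^+_{\Lambda_M}(A_n)^N$. Take $N$-th roots in \cref{lem:renorm} and let $M\to\infty$. We obtain
\begin{equation}\label{eq:infinite}
\mu^+(A_n)\le C_2u_n\qquad\text{for all }n\ge n_0.
\end{equation}

Set $c_*=c_2/(2C_2)$. Suppose $u_n<c_*$ for some $n\ge n_0$. By \eqref{eq:renorm} and \eqref{eq:infinite}, $\mu^+(A_M)\le C_22^{-M/(40n)}$ for all $M\ge40n$. Since $\mu^-(A_M)\ge c_2$, the two measures differ. A minus path from $\Lambda_1$ to $\partial\Lambda_{M+1}$ crosses one of four fixed $4M\times M$ rectangles in the short direction. By \cref{lem:circuit}, this has probability at most $4C_1\mu^+(A_M)^{1/C_1}$. This proves \eqref{eq:arm}.

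Suppose instead that $u_n\ge c_*$ for all $n\ge n_0$. Let $F$ be an increasing event depending on $\Lambda_n$, where $n\ge n_0$. Apply \eqref{eq:un} at the scales $20^{k-1}n,\dots,20n,n$, from the outside in. It shows that with $\mu^+$-probability at least $1-(1-c_*)^k$, no plus path joins $\Lambda_n$ to $\partial\Lambda_{20^kn}$. On this event, the plus exploration from outside leaves a law on $\Lambda_n$ that is dominated by $\mu^-$. Hence $\mu^+(F)\le\mu^-(F)+(1-c_*)^k$ for all $k$, and $\mu^+=\mu^-$.
\end{proof}

\section{Mixing Times and Continuity}\label{sec:main}

\subsection{Rapid mixing under uniqueness}

\begin{proof}[Proof of \cref{thm:main}, part 1]
By \cref{thm:dichotomy}, uniqueness implies $u_n\ge c_*$ for all $n\ge n_0$. Apply \cref{prop:AT} to functions that ignore the face spins. This gives AT with a polynomial multiplier on even tori and under the odd boundary condition. The exponent is absolute because $c_*$ is. The even boundary condition follows by a unit translation. The mixing time is at most the multiplier times $O(|V|^2)$.
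\end{proof}

\begin{remark}
Pinning a site of $D$ to minus turns $\mu_D^-$ into a measure of the same form, and this pinning has probability bounded away from zero. Under uniqueness, the usual telescoping product therefore gives an FPRAS for the partition function of any finite region with even or odd boundary condition.
\end{remark}

\subsection{Slow mixing under coexistence}

The bottleneck below is similar to the one used for large-$q$ Potts models in \cite{GL18}.

\begin{proof}[Proof of \cref{thm:main}, part 2]
By \cref{thm:dichotomy}, \eqref{eq:arm} holds. Let $\mu$ be the torus measure with face spins. Let $L$ be large and $r=\lfloor L/100\rfloor$. Cover the torus by a bounded number of boxes $\Lambda_r(y)$ with $y$ even, and let $S'$ be the intersection of the events $A_r(y)$. Let $S$ be the image of $S'$ under a unit translation followed by a global flip. By (P3), \cref{lem:circuit} and positive association, $\mu(S)=\mu(S')\ge c_3$.

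On $S'$ every plus cluster has diameter at most $4r$, and on $S$ every minus cluster does. By (P4) for a square of side $10r$, the two events are disjoint. So $\mu(S)\le1/2$ and $\Var\mathbf 1_S\ge c_3/2$.

Suppose that $\sigma\in S$ and that changing one site to minus leaves $S$. Then $\sigma$ has a minus path whose ends are at distance at least $r/2-1$, and its cluster has diameter at most $4r$. So for some even site $z$, a minus path joins $\Lambda_1(z)$ to $\partial\Lambda_{\lfloor r/3\rfloor}(z)$ while its cluster avoids $\partial\Lambda_{5r}(z)$.

Fix $z$, and run the minus exploration from the sites at distance at least $5r$ from $z$. Such a path must lie in the unrevealed set, which is a planar region with plus boundary. Its law dominates $\mu^+$, so by \eqref{eq:arm} the path exists with probability $e^{-\Omega(L)}$. Since $S$ is increasing, a union bound over $z$ gives
\[
\sum_v\E[\Var_v\mathbf 1_S]\le O(L^4)\,e^{-\Omega(L)}.
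\]
The optimal AT multiplier of $\mu$ is therefore $e^{\Omega(L)}$. The face spins form an independent factor with multiplier $1$. So the same lower bound holds for the original system, and hence for its mixing time.
\end{proof}

\subsection{Continuity of the transition}

\begin{proof}[Proof of \cref{thm:continuity}]
By \cref{thm:dichotomy}, the non-uniqueness set is $\bigcup_{n\ge n_0}\{u_n<c_*\}$. Each $u_n$ is a continuous function of the parameters, and $c_*$ does not depend on them. So this set is open. Next,
\[
m=\inf_n\big(\mu^+_{\Lambda_n}(\sigma_0=+)-\mu^-_{\Lambda_n}(\sigma_0=+)\big)
\]
is nonnegative and upper semicontinuous. It is thus continuous wherever it vanishes. For the hardcore model, $\lambda_c$ is positive and finite by \cite{Wei06,BCGRT19}. Uniqueness holds on $(0,\lambda_c)$ by definition, and hence at $\lambda_c$.
\end{proof}

\section{Proofs of the Crossing Lemmas}\label{sec:proofs}

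\subsection{Proof of \texorpdfstring{\cref{lem:rsw}}{Lemma 4.2}}

The use of bridges and the division into cases follow the pattern of \cite{DT20}. Self-duality lets us finish each case directly.

\begin{proof}[Proof of \cref{lem:rsw}]
If $h$ is even, lower the top of the band by one and keep $d$. This does not decrease $p$, so we may assume that $h$ is odd. Let $I_-=[-2d,-d]\times\{0\}$ and $I_+=[d,2d]\times\{0\}$. A \emph{bridge} is a minus path in the band from $I_-$ to $I_+$. We claim that
\begin{equation}\label{eq:bridge}
\nu(\text{there is a bridge})\ge(p/5)^4.
\end{equation}
Bridges whose windows differ by a translation by $d$ have interlaced endpoints, so they intersect. Hence at most $\ell/d+3$ consecutive translates of the event give the required crossing. The lemma then follows from \eqref{eq:bridge} and positive association.

To prove \eqref{eq:bridge}, follow a minus path from $[0,d]\times\{0\}$ until it first meets the top, left or right side of $[-20d,21d]\times[0,h]$. By reflection symmetry, either the top or the left side can be reached in this way with probability at least $p/3$.

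\medskip
\noindent\emph{Case 1: the top.} By translation and positive association, with probability at least $p^2/9$ both $I_-$ and $I_+$ are joined to the top within $[-22d,22d]\times[0,h]$. Let $\Gamma_1$ be the leftmost such path from $I_-$, and let $\Gamma_2$ be the rightmost from $I_+$. If they meet, there is a bridge. Otherwise let $D$ be the set of sites strictly between them, and condition on all spins outside $D$.

Let $Q$ be a square of side $h$ in the band that contains both paths. Give it minus boundary on the left and right, and plus boundary above and below. Since $h$ is odd, (P3) and (P4) show that $Q$ has a horizontal minus crossing with probability $1/2$. Freezing $Q\setminus D$ to minus only increases this probability. Each neighbor of $D$ lies on $\Gamma_1\cup\Gamma_2$, or above or below $Q$. So the actual conditional law on $D$ is lower still. A crossing of $Q$ contains a path from $\Gamma_1$ to $\Gamma_2$ through $D$. Thus a bridge exists with probability at least $p^2/18$.

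\medskip
\noindent\emph{Case 2: the left side.} Let $B=[-19d,22d]\times[0,h]$. Let $F$ be the event that both $I_-$ and $I_+$ are joined to the left side of $B$ by minus paths in $B$. Translating by $-2d$ and by $d$ gives $\nu(F)\ge p^2/9$.

Write $x$ for the horizontal coordinate, and call the line $x=12d+3/2$ the \emph{axis}. Let $G$ be the event that $I_-$ is joined to the left side of $B$ by a minus path in $B$ that stays to the left of the axis.

Suppose first that $\nu(G)\ge p^2/18$. The translate of $G$ by $3d$ joins $I_+$ to the left side of $[-16d,16d]\times[0,h]$ within this rectangle. Its mirror image joins $I_-$ to the right side. Two such paths intersect, so a bridge exists with probability at least $p^4/324$.

Otherwise $\nu(F\setminus G)\ge p^2/18$. On $F$, let $\Gamma_1$ be the path from $I_-$ to the left side that is closest to the lower left corner of $B$. Let $\Gamma_2$ be the path from $I_+$ to the left side that is farthest from this corner. On $F\setminus G$, the path $\Gamma_1$ meets the axis. Condition on any disjoint pair $\Gamma_1,\Gamma_2$ such that $\Gamma_1$ meets the axis, and on all spins outside the set $D$ of sites strictly between them. It suffices to show that a bridge exists with conditional probability at least $1/2$.

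Call a path in $D$ from the bottom of $B$ to its left side a \emph{barrier}. By planar duality, there is a bridge unless some barrier is plus. Let $\rho$ be the reflection in the axis; it reverses parity. Let $W$ consist of the sites of $D$ to the right of the axis, their mirror images, and the sites of $B$ on the axis. Let $\xi$ be plus to the left of the axis and minus to its right. Sites on the axis are face centers, so the values of $\xi$ there play no role. The law $\mu_W^\xi$ on $W$ is invariant under $\rho$ followed by a global flip.

We compare the actual law on $D\cap W$ with $\mu_W^\xi$. All sites of $W$ have $x\ge2d+3$, whereas $D$ meets the sides of $B$ only at $x\le2d$. So each neighbor of $D\cap W$ outside that set is of one of two kinds.
\begin{itemize}
\item It lies on $\Gamma_1\cup\Gamma_2$, and its actual spin is minus.
\item It lies in $D\setminus W$. Then it is to the left of the axis, and its spin under $\mu_W^\xi$ is plus.
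\end{itemize}
By (P1) and (P2), $\mu_W^\xi$ dominates the actual law on $D\cap W$. It is plus on $D\setminus W$, so it dominates on all of $D$. It remains to show that a plus barrier has $\mu_W^\xi$-probability at most $1/2$.

By symmetry, this event is as likely as the event that the mirror image of some barrier is minus. The two events are disjoint if $\pi$ meets $\rho\pi'$ for all barriers $\pi$ and $\pi'$. To check this, let $\Omega(\pi)$ be the region of $B$ that $\pi$ cuts off at the lower left corner. It contains $\Gamma_1$. The path $\rho\pi'$ lies in $\{x\ge2d+3\}$ and starts to the right of $B$. If it avoided $\pi$, it would never enter $\Omega(\pi)$, and so it would avoid $\Gamma_1$. However, $\Gamma_1$ passes through a point of the axis. That point lies in $\Omega(\pi')$ and is fixed by $\rho$, so it lies in $\rho\Omega(\pi')$. The end of $\Gamma_1$ on the left side of $B$ lies outside $\rho\Omega(\pi')$. Hence $\Gamma_1$ meets $\rho\pi'$, a contradiction.

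A bridge therefore exists with probability at least $p^2/36$ in this last case. Each of our three lower bounds is at least $(p/5)^4$, which proves \eqref{eq:bridge}.
\end{proof}

\subsection{Proof of \texorpdfstring{\cref{lem:push}}{Lemma 4.3}}

\begin{proof}[Proof of \cref{lem:push}]
The argument does not depend on the position or orientation of the rectangle. Measure heights from its bottom side. By (P2), we may take the boundary condition below it to be minus. Let $q(H)$ be the probability in question when the height is $H$. Then $q(H)=1$ for $H<n$.

Let $n\le H\le L$, and put $k=\lceil(H+1)/4\rceil$ and $H'=3k-1$. Note that $H'\le4H/5$. Consider the infinite strip of heights $[0,4k-1]$, with minus boundary below and plus boundary above. Let $\nu$ be the monotone limit of long rectangles in this strip with plus boundary at both ends. Let $\nu'\le\nu$ be the limit with minus boundary at both ends. Both measures are admissible for every band in the strip. Reflection in the midline, followed by a global flip, exchanges them.

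Consider the band of heights $[2k,3k-1]$. Let $p$ be the $\nu$-probability that a minus path in this band joins a given window to its top.
\begin{itemize}
\item Suppose $p\le1/2$. By positive association, with probability at least $2^{-O(L/H)}$ no window meeting the rectangle is joined in this way. By (P4), a plus path in the band then crosses the width of the rectangle.
\item Suppose $p>1/2$. The same minus connection has probability more than $1/2$ under $\nu'$. So its mirror image, a plus connection across the band of heights $[k,2k-1]$, has probability more than $1/2$ under $\nu$. By \cref{lem:rsw}, a plus path in that band crosses the width of the rectangle with probability at least $2^{-O(L/H)}$.
\end{itemize}
The measure on the rectangle dominates $\nu$. So with probability at least $c_4^{L/H}$, no minus path joins its bottom side to height $H'$.

Run the minus exploration from the sites of height at least $H'$. The event just described says that no minus site on the bottom side is revealed. On this event, every minus path from the bottom side lies in the unrevealed set. That set is contained in the rectangle of height $H'$, and it has plus boundary everywhere except below the bottom side. By (P2),
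\[
q(H)\ge c_4^{L/H}\,q(H').
\]
Iterate until the height falls below $n$. The heights shrink by a factor of at least $5/4$ at each step, so the exponents sum to at most $5L/n$. The lemma holds with $c_1=c_4^5$.
\end{proof}

\end{document}
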